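\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Example}[Definition]{Example}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedthm*}[1]
  {\renewcommand{\thistheoremname}{#1}\begin{genericthm*}}
  {\end{genericthm*}}
\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
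\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Vect}{\mathbf{Vect}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Bimod}{\mathbf{Bimod}}
\newcommand{\Proj}{\mathbf{Proj}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\RMod}{\mathrm{RMod}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Dim}{\mathrm{Dim}}
\newcommand{\Id}{\mathrm{Id}}

\title{Finite Semisimple Module $n$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\fC$ be a multifusion $n$-category over a field of characteristic zero, where $n\geq 1$ is arbitrary and no separability is assumed. We prove that every finite semisimple $\fC$-module $n$-category is the $n$-category of modules over a separable algebra in $\fC$. We also prove that finite semisimple $n$-categories are fully dualizable, and that multifusion $n$-categories and the rigid algebras in them are separable.
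\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Ostrik's theorem \cite{O} presents every finite semisimple module category over a multifusion category as the category of modules over an algebra. D\'ecoppet \cite{D4} proved the corresponding statement for multifusion 2-categories, with an algebra that is rigid. The purpose of this article is to prove the theorem in every categorical dimension and over every field of characteristic zero, with an algebra that is separable.

There are two ways to define multifusion $n$-categories. The first iterates the definition of Douglas and Reutter \cite{DR}. One asks for Cauchy completeness, adjoints, duals, finitely many components, and semisimplicity at the top level (see for instance \cite{KPY}). The second is due to Johnson-Freyd \cite{JF}, and was developed by Kong and Zheng \cite{KZ}. It imposes a dualizability condition, called separability. The first definition can be checked in examples, whereas the second is the one that produces topological field theories. The distinction between them is pointed out in \cite{JF}. In characteristic zero, they are known to agree for $n=1$ by \cite{ENO,DSPS}, and for $n=2$ by \cite{D9,D10}. To our knowledge, their agreement was open for every $n\geq 3$.

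We work with the first definition. It turns out that Ostrik's theorem and the agreement of the two definitions have to be proven together, by an induction on $n$. Separability in dimension $n-1$ gives the enriched $\Hom$ objects in dimension $n$, and the separability of the resulting algebras allows the induction to continue.

\subsection*{Finite Semisimple Module 2-Categories}
\addcontentsline{toc}{subsection}{Finite Semisimple Module 2-Categories}

Let $\fC$ be a multifusion 2-category over an algebraically closed field of characteristic zero. By the main theorem of \cite{D4}, a finite semisimple $\fC$-module 2-category with generator $M$ is equivalent to $\Mod_{\fC}(\underline{\End}(M))$, and the algebra $\underline{\End}(M)$ is rigid. The same holds over a perfect field if both 2-categories are locally separable. Johnson-Freyd and Reutter \cite{JFR} conjectured that, in characteristic zero, rigid algebras in fusion 2-categories are separable. D\'ecoppet proved this in theorem 5.1.1 of \cite{D9}, and extended it to all fields of characteristic zero in theorem 3.1.4 of \cite{D10}. These are the strongest previous forms of the theorem that we know of. The proof goes through the fact that every fusion 2-category is Morita equivalent to a connected one, and so depends on structure theory specific to $n=2$.

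In higher dimensions, Morita theory under the assumption of separability is developed in \cite{GJF,JF,KZ}, and rigid and separable algebras in fusion 3-categories are considered in \cite{BDSY}. An Ostrik theorem for completions of pivotal $n$-categories was announced by Morrison and Walker \cite{MW}. The foundations on Cauchy completion that we rely on have recently been provided by Reutter and Zetto \cite{RZ}.

\subsection*{Finite Semisimple Module $n$-Categories}
\addcontentsline{toc}{subsection}{Finite Semisimple Module $n$-Categories}

Our main theorem is the following.

\begin{namedthm*}{Theorem \ref{thm:main}}
Let $n\geq 1$, and let $\fC$ be a multifusion $n$-category over a field of characteristic zero. For every finite semisimple left $\fC$-module $n$-category $\fM$, there is a separable algebra $A$ in $\fC$ such that $\fM\simeq\Mod_{\fC}(A)$ as left $\fC$-module $n$-categories.
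\end{namedthm*}

\noindent The same induction identifies the two approaches to higher fusion categories.

\begin{namedthm*}{Theorem \ref{thm:induction} and corollary \ref{cor:separable}}
In characteristic zero, a Cauchy complete linear $n$-category is finite semisimple if and only if it is dualizable, and it is then fully dualizable. Every multifusion $n$-category is separable, and its Drinfeld center is multifusion.
\end{namedthm*}

\noindent We also obtain the analogue of the conjecture of \cite{JFR} in all dimensions.

\begin{namedthm*}{Theorem \ref{thm:rigid}}
Let $n\geq 2$, and let $A$ be an algebra in a multifusion $n$-category $\fC$ over a field of characteristic zero. Then $A$ is rigid if and only if it is separable, if and only if $\Mod_{\fC}(A)$ is finite semisimple.
\end{namedthm*}

Let us describe the key step. Given a generator $M$ of $\fM$, consider the module functor $\fC\to\fM$ that it defines, the counit of its adjunction, the counit of that counit, and so on. This process ends with a morphism $G\to I$ in a 1-category, and separability means that this morphism has a section. For $n\geq 2$ the 1-category is braided, but it is not known in advance to be semisimple. The braiding produces a canonical map $I\to G$, and the composite $I\to G\to I$ is a dimension of $G$. This dimension can be computed after forgetting the action of $\fC$. There, everything is semisimple, and $G$ underlies a commutative algebra. Commutativity turns the dimension into a sum of squared norms, which are positive by the argument of \cite{ENO}. No classification result is needed, so this also gives a new proof in the case $n=2$.

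Over an arbitrary field, we show that Ostrik's theorem holds with a rigid algebra when the underlying $n$-categories of $\fC$ and $\fM$ are dualizable (theorem \ref{thm:anyfield}). The above dimension then decides whether the algebra is separable.

\begin{namedthm*}{Theorem \ref{thm:dimension}}
Let $n\geq 2$, let the field $\kk$ be arbitrary, and assume that the underlying $n$-categories of $\fC$ and $\fM$ are dualizable. Let $M$ be a $\fC$-generator of $\fM$ with $\Omega^n(\fM,M)=\kk$. Then $\underline{\End}(M)$ is separable if and only if a scalar $\Dim(\fM,M)$ is non-zero. In characteristic zero, this scalar is a totally positive algebraic integer.
\end{namedthm*}

\noindent Dimension criteria for separability in low dimensions appear in \cite{DSPS,KZ17,D7}. Example \ref{ex:charp} shows that theorem \ref{thm:main} fails in every positive characteristic, for every $n$.

\subsection*{Outline}
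\addcontentsline{toc}{subsection}{Outline}

Section \ref{sec:linear} fixes the framework, and shows that dualizable linear $n$-categories are finite semisimple. Section \ref{sec:split} introduces the dimension of a 1-morphism and proves a splitting criterion, which is the heart of the article. In section \ref{sec:modules}, we compare module $n$-categories with algebras over an arbitrary field. In section \ref{sec:main}, we carry out the induction and derive its consequences.

\section{Linear Higher Categories}\label{sec:linear}

\subsection{Conventions}

We use enriched $\infty$-categories as in \cite{RZ}, and algebras and modules as in \cite{HA}. Let $\cV$ be a presentably symmetric monoidal $\infty$-category. An object $X$ of a presentable $\cV$-module is \emph{atomic} if $\Hom(X,-)$ preserves colimits and the action of $\cV$. A small $\cV$-enriched category $\fX$ is \emph{Cauchy complete} if every atomic object of its presheaf category $\cP(\fX)$ is representable. We will use the following general facts, for which we refer to sections 2 to 4 of \cite{RZ}.

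\begin{itemize}
\item Cauchy complete $\cV$-categories form a presentably symmetric monoidal $\infty$-category $\mathrm{Cat}_+(\cV)$, functorially in $\cV$ (proposition A of \cite{RZ}). Its tensor product $\boxtimes$ is the Cauchy completion of the pointwise one. Its unit is the full subcategory of $\cV$ on the dualizable objects.
\item The functor $\cP$ is symmetric monoidal. It identifies the internal $\Hom$ object $\Fun(\fX,\fY)$ with the category of colimit preserving $\cV$-linear functors $\cP(\fX)\to\cP(\fY)$ that preserve atomic objects. A $\cV$-module generated by a set of atomic objects is the category of presheaves on that set.
\item The $\cV$-module $\cP(\fX)$ is dualizable with dual $\cP(\fX^{op})$. The evaluation extends $\Hom_{\fX}$, and the coevaluation picks out the diagonal bimodule.
\end{itemize}

Fix a field $\kk$. Let $\cV_0$ be the category of all $\kk$-vector spaces, and set $\cV_n:=\mathrm{Cat}_+(\cV_{n-1})$. A \emph{linear $n$-category} is a category enriched over $\cV_{n-1}$, and a linear 0-category is a vector space. Thus, $\cV_n$ consists of the small Cauchy complete linear $n$-categories, and is itself a linear $(n+1)$-category. We write $n\Vect$ for its unit, so that $(n+1)\Vect$ is the full subcategory of $\cV_n$ on the dualizable objects. Inductively, $\cV_n$ is semiadditive, and its objects have finite direct sums for $n\geq 1$. For an algebra $\fC$ in $\cV_n$, we write $\Sigma\fC$ for the Cauchy completion of its delooping, and $\fC^{mop}$ for its monoidal opposite.

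Linear $n$-categories have underlying weak $n$-categories. Let $n\mathrm{Cat}_+$ be obtained by applying $\mathrm{Cat}_+$ to the $\infty$-category of spaces $n$ times. Its objects are the \emph{fully Cauchy complete} $(\infty,n)$-categories. By functoriality, linearization induces a left adjoint $n\mathrm{Cat}_+\to\cV_n$, whose right adjoint takes the underlying $n$-category. In particular, the underlying $n$-category of an object of $\cV_n$ is fully Cauchy complete, and limits in $\cV_n$ are computed on underlying $n$-categories.

We say that an $n$-category \emph{has adjoints} if every $j$-morphism with $1\leq j<n$ has a left and a right adjoint. Given an object $Y$ of a linear $r$-category $\fK$, we set $\Omega(\fK,Y):=\End(Y)$, pointed by the identity. Iterating, we get linear $(r-j)$-categories $\Omega^j(\fK,Y)$, whose base points we denote by $I$ for $j\geq 1$. The last one, $\Omega^r(\fK,Y)$, is a $\kk$-algebra. We omit $Y$ when it is the unit of a monoidal structure.

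\begin{Lemma}\label{lem:monadic}
Let $U:\fK\to\fL$ be the forgetful functor from the modules over a colimit preserving $\cV_n$-linear monad $T$ on a presentable $\cV_n$-module. Let $X,Y$ be objects of $\fK$.
\begin{enumerate}
\item The map $\Omega^{n+1}(\fK,Y)\to\Omega^{n+1}(\fL,UY)$ is injective.
\item If $\Hom_{\fL}(T^jUX,UY)$ has adjoints for all $j\geq 0$, then so does $\Hom_{\fK}(X,Y)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The bar resolution of $X$ exhibits $\Hom_{\fK}(X,Y)$ as the limit of a cosimplicial object with terms $\Hom_{\fL}(T^jUX,UY)$. The projection to the term $j=0$ is $U$. Take $X=Y$ and apply $\Omega^n$. The limit of a cosimplicial vector space embeds in its zeroth term, which proves the first claim.

By \cite{RV}, the space of extensions of a 1-morphism to a coherent adjunction is empty or contractible. So the existence of right adjoints, or of left adjoints, is equivalent to being local with respect to a map from the walking arrow to the walking adjunction. This condition is closed under limits. As $\Hom$ objects in a limit are limits of $\Hom$ objects, the same holds for higher morphisms.
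\end{proof}

\subsection{Retracts}

Let $S$ be a set of objects in a linear $n$-category $\fX$. We write $\langle S\rangle$ for the full subcategory on the objects $Y$ such that the restriction $\cP(S\cup\{Y\})\to\cP(S)$ is an equivalence. This restriction has a fully faithful left adjoint. So the condition says exactly that a morphism of presheaves that is invertible on $S$ is invertible at $Y$. It follows that a linear functor $F$ sends $\langle S\rangle$ into $\langle F(S)\rangle$. If $S$ lies in a Cauchy complete full subcategory, then so does $\langle S\rangle$, which is then the Cauchy completion of $S$. We say that $S$ \emph{generates} $\fX$ if $\langle S\rangle=\fX$.

The next notion is called a condensation in \cite{GJF}.

\begin{Definition}
An object $Y$ of an $(\infty,n)$-category is a \emph{retract} of $X$ if there are 1-morphisms $f:X\to Y$ and $g:Y\to X$ such that $\Id_Y$ is a retract of $f\circ g$ in $\End(Y)$. For $n=0$, being a retract means being equivalent.
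\end{Definition}

Retracts are preserved by all functors, covariant or contravariant. We need the following result, which is proposition E of \cite{RZ}. The case of right adjoints follows from that of left adjoints by reversing 1-morphisms.

\begin{Proposition}[Reutter--Zetto]\label{prop:RZ}
Let $n\geq 2$, and let $\fX$ be an $(\infty,n)$-category whose $\Hom$ categories are fully Cauchy complete. In $\Fun([1],\fX)$, a retract of an equivalence is an equivalence, and a retract of a left (resp.\ right) adjoint is a left (resp.\ right) adjoint.
\end{Proposition}

The following lemma is a linear version of theorem 4.2.2 of \cite{GJF} and of theorem 5.21 of \cite{RZ}.

\begin{Lemma}\label{lem:retracts}
Let $\fX$ be a linear $n$-category with finite direct sums. An object $Y$ lies in $\langle S\rangle$ if and only if it is a retract of a finite direct sum of objects of $S$.
\end{Lemma}
\begin{proof}
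This is classical for $n=1$. Let $n\geq 2$, and proceed by induction.

A morphism of presheaves on $\fX$ is a contravariant functor to $\Fun([1],\cV_{n-1})$. If it is invertible on $S$, then it is invertible on finite direct sums of objects of $S$. It is then invertible on their retracts by proposition \ref{prop:RZ}.

Conversely, let $Y$ lie in $\langle S\rangle$, so that $Y$ is an atomic presheaf on $S$. Apply $\Hom(Y,-)$ to its bar resolution. This exhibits $\End(Y)$ as the colimit in $\cV_{n-1}$ of a simplicial object with zeroth term $\coprod_{X\in S}\Hom(X,Y)\boxtimes\Hom(Y,X)$. A colimit in $\cV_{n-1}$ is generated by the images of its terms, and a tensor product is generated by the pure tensors. Hence, $\End(Y)$ is generated by the composites $Y\to X\to Y$ with $X$ in $S$. By induction, $\Id_Y$ is a retract of a finite direct sum of composites $Y\to X_i\to Y$. This sum factors through $\bigoplus_i X_i$, so $Y$ is a retract of $\bigoplus_i X_i$.
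\end{proof}

\subsection{Finite Semisimple and Dualizable $n$-Categories}

\begin{Definition}\label{def:fs}
A finite semisimple 0-category is a finite dimensional vector space. A finite semisimple 1-category is the category of finite dimensional modules over a finite dimensional semisimple algebra. For $n\geq 2$, an object $\fX$ of $\cV_n$ is \emph{finite semisimple} if:
\begin{enumerate}
\item Its $\Hom$ objects are finite semisimple $(n-1)$-categories;
\item Its 1-morphisms have left and right adjoints;
\item It is generated by a single object.
\end{enumerate}
For $n\geq 1$, a \emph{multifusion $n$-category} is an algebra $(\fC,\Box,I)$ in $\cV_n$ that is finite semisimple, and whose objects have left and right duals. A \emph{finite semisimple left $\fC$-module $n$-category} is a left $\fC$-module $(\fM,\Diamond)$ in $\cV_n$ that is finite semisimple.
\end{Definition}

\begin{Remark}
The third condition is often phrased as the finiteness of the set of connected components. A generator is then obtained by summing one simple object from each component. For $n=2$, we recover the finite semisimple 2-categories of \cite{DR}, which are called compact semisimple in \cite{D5} when $\kk$ is arbitrary.
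\end{Remark}

We say that a linear $n$-category is \emph{dualizable} if it is a dualizable object of $\cV_n$. These are the separable $n$-categories of \cite{KZ}. They are closed under $\boxtimes$ and $\Fun$. As $(n+1)\Vect$ is Cauchy complete, they are also closed under finite direct sums and retracts.

\begin{Lemma}\label{lem:dualizable}
Let $n\geq 1$, and let $\fX$ be an object of $\cV_n$.
\begin{enumerate}
\item The $n$-category $\fX$ is dualizable if and only if its $\Hom$ objects are dualizable and its diagonal bimodule is atomic.
\item If $\fX$ is dualizable, then every presheaf on $\fX$ with dualizable values is representable.
\item Linear functors between dualizable $n$-categories have both adjoints.
\end{enumerate}
\end{Lemma}
\begin{proof}
Since $\cP$ is symmetric monoidal and duals are unique, $\fX$ is dualizable if and only if the evaluation and coevaluation of $\cP(\fX)$ preserve atomic objects. This is the first claim. In that case, the dual of $\fX$ is $\fX^{op}$ with evaluation $\Hom_{\fX}$. So the Yoneda embedding $\fX\to\Fun(\fX^{op},n\Vect)$ is an equivalence, which is the second claim. Finally, let $F:\fX\to\fY$ be a functor between dualizable $n$-categories. The presheaves $\Hom(F(-),Y)$ are representable by the first two claims, so $F$ has a right adjoint. Applying this to $F^{op}$ gives a left adjoint.
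\end{proof}

The existence of adjoints in the next proposition was anticipated in \cite{GJF}. Its non-linear counterpart is theorem C of \cite{RZ}.

\begin{Proposition}\label{prop:dualfs}
Over any field, dualizable $n$-categories are finite semisimple.
\end{Proposition}
\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Let $\fX$ be dualizable. As $(n+1)\Vect$ is generated by $n\Vect$, lemma \ref{lem:retracts} gives functors $f:n\Vect^{\oplus s}\to\fX$ and $g:\fX\to n\Vect^{\oplus s}$ such that $\Id_{\fX}$ is a retract of $fg$. Every object $X$ is then a retract of $fg(X)$. Hence, $\fX$ is generated by $f(I,\dots,I)$.

If $n=1$, then $\fX\simeq\Sigma R$ for an algebra $R$. By lemma \ref{lem:dualizable}, $R$ is finite dimensional and projective as a bimodule over itself. So it is semisimple.

Let $n\geq 2$. The $\Hom$ objects of $\fX$ are finite semisimple by lemma \ref{lem:dualizable} and induction. Let $\phi$ be a 1-morphism of $\fX$. Evaluation at $\phi$ is a functor $\End(\fX)\to\Fun([1],\fX)$, so $\phi$ is a retract of $fg(\phi)$. Now, $g(\phi)$ is a tuple of functors between dualizable $(n-1)$-categories, and has both adjoints by lemma \ref{lem:dualizable}. Hence $fg(\phi)$ has both adjoints, and so does $\phi$ by proposition \ref{prop:RZ}.
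\end{proof}

In particular, the symmetric monoidal $(n+1)$-category $(n+1)\Vect$ has adjoints. Thus, dualizable $n$-categories are fully dualizable.

\section{Splitting Morphisms}\label{sec:split}

\subsection{Iterated Counits}

Let $f:X\to Y$ be a 1-morphism in a linear $r$-category $\fK$, with $r\geq 1$. Set $\epsilon_0:=f$. Let $j\leq r-2$, and suppose that the 1-morphism $\epsilon_j$ of $\Omega^j(\fK,Y)$ has been defined and has a right adjoint $\epsilon_j^*$. We then let
$$\epsilon_{j+1}:\epsilon_j\circ\epsilon_j^*\to I$$
be the counit, regarded as a 1-morphism of $\Omega^{j+1}(\fK,Y)$. We call these the \emph{iterated counits} of $f$. They all exist if $f$ has a right adjoint and $\End(Y)$ has adjoints. The last one, $\epsilon_{r-1}$, is a morphism in the 1-category $\Omega^{r-1}(\fK,Y)$.

\begin{Definition}
The 1-morphism $f$ is \emph{split} if its iterated counits exist and $\epsilon_{r-1}$ has a section. It is \emph{dominant} if the map given by whiskering with $f$,
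$$w_f:\Omega^r(\fK,Y)\to\Omega^{r-1}(\Hom(X,Y),f),$$
is injective.
\end{Definition}

Linear functors preserve split 1-morphisms. If $f$ is split, then $Y$ is a retract of $X$. For $r\geq 2$, the 1-morphism $f$ is split if and only if it has a right adjoint and $\epsilon_1$ is split. The next lemma is a form of the categorical Schur lemma of \cite{DR,JF}.

\begin{Lemma}\label{lem:schur}
Assume that the iterated counits of $f$ exist. Then the targets of the maps $w_{\epsilon_j}$ are isomorphic, compatibly with these maps. In particular, if $f$ is dominant and $\Omega^{r-1}(\fK,Y)$ is semisimple, then $f$ is split.
\end{Lemma}
\begin{proof}
The adjunction gives an equivalence $\Hom(f,h\circ f)\simeq\Hom(f\circ f^*,h)$, natural in $h\in\End(Y)$. For $h=\Id_Y$, it sends $\Id_f$ to $\epsilon_1$. By naturality, it identifies whiskering an endomorphism of $\Id_Y$ by $f$ with precomposing it with $\epsilon_1$. Applying $\Omega^{r-2}$ identifies $w_f$ with $w_{\epsilon_1}$, and we iterate.

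If $f$ is dominant, it follows that $z\circ\epsilon_{r-1}=0$ implies $z=0$ for every endomorphism $z$ of $I$. In a semisimple category, this forces $\epsilon_{r-1}$ to be an epimorphism, so it has a section.
\end{proof}

Let $G$ be an object with a dual in a braided monoidal linear category with braiding $c$. We set
$$d(G):\ I\xrightarrow{coev}G\otimes G^{\vee}\xrightarrow{\ c\ }G^{\vee}\otimes G\xrightarrow{\ ev\ }I.$$
This element of $\End(I)$ depends only on the isomorphism class of $G$. It is additive in $G$, and is preserved by braided monoidal functors.

\begin{Definition}
Assume that $r\geq 3$, that $f$ has a right adjoint, and that $\End(Y)$ has adjoints. Then $\Omega^{r-1}(\fK,Y)$ is a braided monoidal category with duals. The \emph{dimension} of $f$ is
$$\Dim(f):=d(\epsilon_{r-2}\circ\epsilon_{r-2}^*)\in\Omega^r(\fK,Y).$$
\end{Definition}

\begin{Lemma}\label{lem:cotrace}
If $\Dim(f)$ is invertible, then $f$ is split.
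\end{Lemma}
\begin{proof}
The object $G=\epsilon_{r-2}\circ\epsilon_{r-2}^*$ is the comonad of an adjunction. So it is a coalgebra with counit $\epsilon_{r-1}$. Write $\Delta$ for its comultiplication, and put
$$t:\ I\xrightarrow{coev}G\otimes G^{\vee}\xrightarrow{\Delta\otimes 1}G\otimes G\otimes G^{\vee}\xrightarrow{1\otimes(ev\circ c)}G.$$
Counitality gives $\epsilon_{r-1}\circ t=d(G)$. Thus, $t\circ d(G)^{-1}$ is a section of $\epsilon_{r-1}$.
\end{proof}

\subsection{Positivity}

Let $Z$ be an object of a multifusion 1-category with $\End(Z)=\kk$. There are unique simple summands $I_a$ and $I_b$ of the unit with $Z=I_a\otimes Z\otimes I_b$, and their endomorphism algebras are $\kk$. By semisimplicity, a single object $Z^{\vee}$ is both a left and a right dual of $Z$. Choose units and counits for the two dualities:
$$u:I_a\to Z\otimes Z^{\vee},\quad e:Z^{\vee}\otimes Z\to I_b,\quad u':I_b\to Z^{\vee}\otimes Z,\quad e':Z\otimes Z^{\vee}\to I_a.$$
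The \emph{squared norm} $|Z|^2:=(e'\circ u)(e\circ u')\in\kk$ is independent of these choices (see \cite{Mu,ENO}). It is non-zero, because $I_a$ and $I_b$ have multiplicity one in $Z\otimes Z^{\vee}$ and $Z^{\vee}\otimes Z$ respectively. The following lemma is the multifusion version of theorem 2.3 of \cite{ENO}, and we adapt their proof.

\begin{Lemma}\label{lem:norm}
If $\kk$ is algebraically closed of characteristic zero, then $|Z|^2$ is a totally positive algebraic integer.
\end{Lemma}
\begin{proof}
Write $\cE$ for the multifusion category. We first reduce to the pivotal case. By Ocneanu rigidity (theorem 2.31 of \cite{ENO}), $\cE$ has finitely many monoidal autoequivalences up to isomorphism. So there is a monoidal isomorphism $\gamma$ from the identity to the $N$-th power of the double dual functor, for some $N\geq 1$. Consider the pairs $(W,\alpha)$, where $\alpha:W\to W^{\vee\vee}$ is an isomorphism whose $N$-fold iterate is $\gamma_W$. They form a monoidal category with duals, and the maps $\alpha$ give a pivotal structure. Every simple object of $\cE$ has exactly $N$ lifts, differing by $N$-th roots of unity. Every pair is a direct sum of such lifts, since an operator of finite order is diagonalizable. So we have a pivotal multifusion category, in which a lift of $Z$ has the same squared norm as $Z$.

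Assume now that $\cE$ is pivotal, and let $R$ be the Grothendieck ring of $I_a\otimes\cE\otimes I_a$. The pivotal dimension is a ring homomorphism $\chi:R\to\kk$. Its value on $Z\otimes Z^{\vee}$ is the product of two nested loops, which is $|Z|^2$. Hence, $|Z|^2$ is an eigenvalue of left multiplication by $[Z\otimes Z^{\vee}]$ on $R$. Let $P$ be the integer matrix of the functor $Z\otimes -$ from $I_b\otimes\cE\otimes I_a$ to $I_a\otimes\cE\otimes I_a$. By adjunction, this multiplication has matrix $PP^T$. So $|Z|^2$ is an algebraic integer whose conjugates are non-negative real numbers. They are non-zero because $|Z|^2$ is.
\end{proof}

\begin{Proposition}\label{prop:positive}
Let $r\geq 3$, and let $f:X\to Y$ be a dominant 1-morphism with a right adjoint in a linear $r$-category $\fK$. Assume that $\End(Y)$ is finite semisimple.
\begin{enumerate}
\item If $\kk$ has characteristic zero, then $\Dim(f)$ is invertible.
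\item If $\Omega^{r-1}(\Hom(X,Y),f)=\kk$, then $\Dim(f)$ is a non-zero element of $\kk$. In characteristic zero, it is a totally positive algebraic integer.
\end{enumerate}
\end{Proposition}
\begin{proof}
By lemma \ref{lem:schur}, we may replace $\fK$ by $\Omega^{r-3}(\fK,Y)$ and $f$ by $\epsilon_{r-3}$. So we assume that $r=3$. Write $T=f\circ f^*$, and let $Z:T\to I$ be the counit $\epsilon_1$. It is a 1-morphism in the finite semisimple 2-category $\End(Y)$. We regard it as an object of the multifusion 1-category $\cE$ of endomorphisms of $I\oplus T$. One of the diagonal blocks of $\cE$ is the braided category $\cB=\Omega^2(\fK,Y)$. Let $Z^{\vee}$ be the left adjoint of $Z$, and let $A=Z\circ Z^{\vee}$ be the associated algebra in $\cB$, with multiplication $m$. Left and right duals in $\cE$ are isomorphic, so $\Dim(f)=d(A)$. By lemma \ref{lem:schur}, the map $\End_{\cB}(I)\to\End(Z)$ is injective, and $\End(Z)\cong\Omega^2(\Hom(X,Y),f)$.

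We claim that $A$ is commutative. The argument is that of lemma 3.5 of \cite{DMNO}. Whiskering by $f$ is a monoidal functor $\Phi:\cB\to\End(f)$. The interchanger gives isomorphisms $\sigma_{B,\phi}:\Phi(B)\circ\phi\cong\phi\circ\Phi(B)$, natural in $\phi\in\End(f)$, which restrict to the braiding of $\cB$. The equivalence $\End(f)\simeq\Hom(T,I)$ is an equivalence of left $\cB$-module categories that sends $\Id_f$ to $Z$. Now $A$ is the internal endomorphism algebra of $Z$, so it is also that of $\Id_f$. This means that there is a morphism $\kappa:\Phi(A)\to\Id_f$ inducing bijections
$$\Hom_{\cB}(B,A)\cong\Hom(\Phi(B),\Id_f),$$
under which $m$ corresponds to $\kappa\otimes\kappa$. Naturality of $\sigma_{A,-}$ with respect to $\kappa$ gives $(\kappa\otimes\kappa)\circ\sigma_{A,\Phi(A)}=\kappa\otimes\kappa$. Hence $m\circ c=m$, as claimed.

Suppose first that $\End(Z)=\kk$, and use the notations introduced above for $Z$. We have $m=1\otimes e\otimes 1$. The morphisms $p=e'\circ m$ and $q=(1\otimes u'\otimes 1)\circ u$ are the nested evaluation and coevaluation that exhibit $A$ as its own dual. Therefore,
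\begin{equation}\label{eqn:norm}
d(A)=p\circ c\circ q=e'\circ m\circ c\circ q=e'\circ m\circ q=|Z|^2.
\end{equation}
This is non-zero. Together with lemma \ref{lem:norm}, applied after extending scalars, this proves the second claim.

For the first claim, extend scalars in $\cE$ to the algebraic closure of $\kk$. In characteristic zero, this preserves semisimplicity. It also preserves the commutativity of $A$ and the injectivity of $\End_{\cB}(I)\to\End(Z)$, and it reflects the invertibility of $d(A)$. Decompose $Z=\bigoplus_i Z_i$ into simple objects. The projections onto the $Z_i$ are idempotents in $\End(Z)\cong\Hom_{\cB}(I,A)$. Left multiplication by the $i$-th idempotent projects $A$ onto $Z_i\circ Z^{\vee}$, and right multiplication projects $A$ onto $Z\circ Z_i^{\vee}$. These two operations agree, because $A$ is commutative. Thus, $Z_i\circ Z_j^{\vee}=0$ for $i\neq j$, and $A$ is the product of the commutative algebras $A_i=Z_i\circ Z_i^{\vee}$.

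Let $\pi_i$ be the primitive idempotent of $\End_{\cB}(I)$ that acts as the identity on $Z_i$. Applying (\ref{eqn:norm}) to each $A_i$, we get
$$d(A)=\sum_i|Z_i|^2\,\pi_i.$$
Every primitive idempotent of $\End_{\cB}(I)$ occurs in this sum, by injectivity. So every coordinate of $d(A)$ is a non-empty sum of squared norms. Such a sum is non-zero by lemma \ref{lem:norm}.
\end{proof}

\subsection{The Splitting Criterion}

Note that no semisimplicity is required of $\fK$ in the following statement.

\begin{Theorem}\label{thm:criterion}
Assume that $\kk$ has characteristic zero and that $r\geq 3$. Let $U:\fK\to\fL$ be a linear functor between linear $r$-categories, and let $f:X\to Y$ be a 1-morphism of $\fK$. Suppose that:
\begin{enumerate}
\item The 1-morphism $f$ has a right adjoint, and $\End_{\fK}(Y)$ has adjoints;
\item The map $\Omega^r(\fK,Y)\to\Omega^r(\fL,UY)$ is injective;
\item The $(r-1)$-category $\End_{\fL}(UY)$ is finite semisimple, and $U(f)$ is dominant.
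\end{enumerate}
Then $f$ is split.
\end{Theorem}
\begin{proof}
The functor $U$ preserves iterated counits, and induces a braided monoidal functor on $\Omega^{r-1}$. So it sends $\Dim(f)$ to $\Dim(U(f))$, which is invertible by proposition \ref{prop:positive}. Now $\Omega^r(\fK,Y)$ is a subalgebra of the finite dimensional algebra $\Omega^r(\fL,UY)$. Hence, $\Dim(f)$ is invertible in $\Omega^r(\fK,Y)$, and lemma \ref{lem:cotrace} applies.
\end{proof}

\section{Module $n$-Categories and Algebras}\label{sec:modules}

In this section, $\kk$ is arbitrary and $n\geq 1$. We fix an algebra $\fC$ in $\cV_n$ whose underlying $n$-category is dualizable, and which is generated by objects having left and right duals. Left $\fC$-modules form a linear $(n+1)$-category $\LMod_{\fC}(\cV_n)$, whose $\Hom$ objects we denote by $\Fun_{\fC}(\fM,\fN)$ and $\End_{\fC}(\fM)$. Equivalently, $\Fun_{\fC}(\fM,\fN)$ consists of the colimit preserving $\cP(\fC)$-linear functors $\cP(\fM)\to\cP(\fN)$ that preserve atomic objects. When we call a module dualizable, we always refer to its underlying $n$-category.

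\subsection{Module Functors}

\begin{Lemma}\label{lem:modadjoints}
Let $\fM$ and $\fN$ be dualizable left $\fC$-modules. Then every module functor $F:\fM\to\fN$ has a right adjoint in $\LMod_{\fC}(\cV_n)$, and the $n$-category $\Fun_{\fC}(\fM,\fN)$ has adjoints.
\end{Lemma}
\begin{proof}
The right adjoint of $\cP(F)$ is the restriction functor $F^*$. It preserves colimits and the action of $\cV_{n-1}$, and it preserves atomic objects by lemma \ref{lem:dualizable}. By corollary 7.3.2.7 of \cite{HA}, $F^*$ is lax $\cP(\fC)$-linear, compatibly with the unit and counit. It remains to see that the structure maps $C\Diamond F^*(N)\to F^*(C\Diamond N)$ are invertible. Suppose that $C$ has a dual $C'$ such that $C'\Diamond -$ is left adjoint to $C\Diamond -$. Then the structure map represents the composite equivalence
\begin{align*}
\Hom(M,C\Diamond F^*(N))&\simeq\Hom(F(C'\Diamond M),N)\\
&\simeq\Hom(C'\Diamond F(M),N)\simeq\Hom(M,F^*(C\Diamond N)).
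\end{align*}
The objects $C$ for which the structure maps are invertible are closed under colimits and the action of $\cV_{n-1}$. So they exhaust $\cP(\fC)$.

The $n$-categories $\Fun(\fC^{\boxtimes j}\boxtimes\fM,\fN)$ are dualizable, so they have adjoints by proposition \ref{prop:dualfs}. The last claim therefore follows from lemma \ref{lem:monadic}.
\end{proof}

\begin{Corollary}\label{cor:tensor}
The algebra $\fC$ is multifusion. If $\fC$ and $\fD$ are multifusion $n$-categories with dualizable underlying $n$-categories, then so is $\fC\boxtimes\fD$.
\end{Corollary}
\begin{proof}
We have $\End_{\fC}(\fC)\simeq\fC^{mop}$, so lemma \ref{lem:modadjoints} gives duals on one side. Applying it to $\fC^{mop}$ gives duals on the other side. Then $\fC$ is multifusion by proposition \ref{prop:dualfs}. The second claim follows, as $\fC\boxtimes\fD$ is generated by pure tensors, which have duals.
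\end{proof}

\begin{Definition}
An object $M$ of a left $\fC$-module $\fM$ is a \emph{$\fC$-generator} if the objects $C\Diamond M$ generate $\fM$. We write $F_M:\fC\to\fM$ for the module functor $C\mapsto C\Diamond M$. The module $\fM$ is \emph{separable} if it is an atomic object of $\LMod_{\fC}(\cV_n)$.
\end{Definition}

Every finite semisimple module has a $\fC$-generator, namely any generator of its underlying $n$-category. By lemma \ref{lem:retracts}, a module is separable if and only if it is a retract of $\fC^{\oplus s}$ for some $s$.

\begin{Lemma}\label{lem:dominant}
If $M$ is a $\fC$-generator of $\fM$, then $F_M$ is dominant both in $\cV_n$ and in $\LMod_{\fC}(\cV_n)$. If $\fM$ is moreover dualizable, then $F_M$ is split in $\cV_n$.
\end{Lemma}
\begin{proof}
Let $S$ be the image of $F_M$. Then $\End(\fM)$ is a full subcategory of $\Fun(S,\cP(\fM))$, which is monadic over $\prod_S\cP(\fM)$. By lemma \ref{lem:monadic}, the map
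$$\Omega^n\End(\fM)\to\prod_{C}\Omega^n(\fM,C\Diamond M)$$
is injective. It factors through whiskering with $F_M$, so $F_M$ is dominant in $\cV_n$. The map $\Omega^n\End_{\fC}(\fM)\to\Omega^n\End(\fM)$ is injective by the same lemma, and it commutes with whiskering. So $F_M$ is dominant in $\LMod_{\fC}(\cV_n)$.

If $\fM$ is dualizable, then $F_M$ has a right adjoint, and $\End(\fM)$ is finite semisimple by proposition \ref{prop:dualfs}. We conclude by lemma \ref{lem:schur}.
\end{proof}

\begin{Lemma}\label{lem:sepmodule}
Let $\fM$ be a dualizable left $\fC$-module with $\fC$-generator $M$. Then $\fM$ is separable if and only if $F_M$ is split in $\LMod_{\fC}(\cV_n)$. In this case, $\Fun_{\fC}(\fM,\fN)$ is dualizable for every dualizable module $\fN$.
\end{Lemma}
\begin{proof}
If $F_M$ is split, then $\fM$ is a retract of $\fC$, and so is separable. Conversely, let $\fM$ be a retract of $\fC^{\oplus s}$. Then $\Fun_{\fC}(\fM,\fN)$ is a retract of $\fN^{\oplus s}$, and so is dualizable. In particular, $\End_{\fC}(\fM)$ is finite semisimple. Thus, $F_M$ is split by lemmas \ref{lem:modadjoints}, \ref{lem:dominant}, and \ref{lem:schur}.
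\end{proof}

\subsection{Algebras}

Let $A$ be an algebra in $\fC$ with multiplication $\mu$. Right $A$-modules in $\cP(\fC)$ form a presentable $\cV_{n-1}$-module $\RMod_A(\cP(\fC))$. We write $\Mod_{\fC}(A)$ for the full subcategory of modules whose underlying object lies in $\fC$. The linear $n$-category $\Bimod_{\fC}(A)$ of $(A,A)$-bimodules is defined in the same way. We write $\Proj_{\fC}(A)$ for the full subcategory of atomic right $A$-modules. It is generated by the free modules $C\Box A$, so it is a left $\fC$-module with $\fC$-generator $A$. Its presheaf category is $\RMod_A(\cP(\fC))$.

\begin{Definition}
The algebra $A$ is \emph{separable} if $\mu:A\Box A\to A$ is split in $\Bimod_{\fC}(A)$. For $n\geq 2$, it is \emph{rigid} if $\mu$ has a right adjoint in $\Bimod_{\fC}(A)$.
\end{Definition}

This is the usual notion of separability for $n=1$, that of \cite{JFR,D4} for $n=2$, and that of \cite{BDSY} for $n=3$.

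\begin{Proposition}\label{prop:proj}
Let $A$ be an algebra in $\fC$, and set $\fM=\Proj_{\fC}(A)$.
\begin{enumerate}
\item We have $\fM\subseteq\Mod_{\fC}(A)$. The algebra $A$ is separable if and only if $F_A:\fC\to\fM$ is split in $\LMod_{\fC}(\cV_n)$.
\item If $\fM$ is dualizable, then $\fM=\Mod_{\fC}(A)$. If moreover $n\geq 2$, then $A$ is rigid.
\item The algebra $A$ is separable if and only if $\fM$ is a separable module. In this case, $\fM$ is dualizable.
\end{enumerate}
\end{Proposition}
\begin{proof}
The forgetful functor $\RMod_A(\cP(\fC))\to\cP(\fC)$ is $\cP(\fC)$-linear and preserves colimits. It sends the generators $C\Box A$ into $\fC$, so it sends $\fM$ into $\fC$. It therefore restricts to a right adjoint $F_A^*$ of $F_A$ in $\LMod_{\fC}(\cV_n)$. By the Eilenberg--Watts theorem (theorem 4.8.4.1 of \cite{HA}), colimit preserving $\cP(\fC)$-linear endofunctors of $\RMod_A(\cP(\fC))$ are given by $(A,A)$-bimodules. Thus, $\End_{\fC}(\fM)$ is the full subcategory of $\Bimod_{\fC}(A)$ on the bimodules that are atomic as right modules. The counit $F_AF_A^*\to\Id_{\fM}$ corresponds to $\mu$. This proves the first claim.

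Assume that $\fM$ is dualizable. By lemma \ref{lem:dominant}, $\Id_{\fM}$ is a retract of $F_AF_A^*$ in $\End(\fM)$. Extend these endofunctors to $\cP(\fM)$, and evaluate them at an object $N$ of $\Mod_{\fC}(A)$. We find that $N$ is a retract of the free module $N\Box A$, so $N$ is atomic by lemma \ref{lem:retracts}. If $n\geq 2$, then $\mu$ has a right adjoint, as $\End_{\fC}(\fM)$ has adjoints by lemma \ref{lem:modadjoints}.

Finally, if $A$ is separable, then $\fM$ is a retract of $\fC$ by the first claim, and so is separable. If $\fM$ is separable, then it is a retract of $\fC^{\oplus s}$, and so is dualizable. Then $F_A$ is split by lemma \ref{lem:sepmodule}, so $A$ is separable.
\end{proof}

The next theorem extends the version of the main theorem of \cite{D4} over perfect fields, with dualizability playing the role of local separability. The strategy of its proof is that of \cite{O,D4}.

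\begin{Theorem}\label{thm:anyfield}
Let $\fM$ be a dualizable left $\fC$-module with $\fC$-generator $M$. Then $\underline{\End}(M):=F_M^*(M)$ is an algebra in $\fC$, and there is an equivalence of left $\fC$-modules
$$\fM\simeq\Mod_{\fC}(\underline{\End}(M)).$$
This algebra is rigid if $n\geq 2$. It is separable if and only if $\fM$ is separable.
\end{Theorem}
\begin{proof}
By lemma \ref{lem:modadjoints}, the right adjoint $F_M^*:\cP(\fM)\to\cP(\fC)$ preserves colimits and atomic objects, and is $\cP(\fC)$-linear. It is conservative because $M$ is a $\fC$-generator. These conditions imply the hypotheses of the monadicity theorem for module categories (proposition 4.8.5.8 of \cite{HA}). So there is an algebra $A$ in $\cP(\fC)$, and an equivalence of $\cP(\fC)$-modules $\cP(\fM)\simeq\RMod_A(\cP(\fC))$ that sends $M$ to $A$. The underlying object of $A$ is $F_M^*(M)$, which lies in $\fC$. Passing to atomic objects gives $\fM\simeq\Proj_{\fC}(A)$. All the claims now follow from proposition \ref{prop:proj}.
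\end{proof}

\section{Separability of Finite Semisimple Module $n$-Categories}\label{sec:main}

\subsection{Main Theorem}

In this subsection and the next, $\kk$ has characteristic zero. We use the following consequence of \cite{ENO}, which is corollary 2.6.9 of \cite{DSPS} in the arXiv numbering. If $\mathcal{M}$ is a finite semisimple module category over a multifusion 1-category $\mathcal{C}$, then $\End_{\mathcal{C}}(\mathcal{M})$ is semisimple.

\begin{Theorem}\label{thm:induction}
The following statements hold for every $n\geq 1$.
\begin{enumerate}
\item[$(a_n)$] Every finite semisimple $n$-category is dualizable.
\item[$(b_n)$] Every finite semisimple module $n$-category over a multifusion $n$-category is separable.
\end{enumerate}
\end{Theorem}
\begin{proof}
Finite dimensional semisimple algebras are separable in characteristic zero. So $(a_1)$ follows from lemma \ref{lem:dualizable}.

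We show that $(a_n)$ implies $(b_n)$. Let $\fM$ be a finite semisimple module over the multifusion $n$-category $\fC$, and let $M$ be a $\fC$-generator. By $(a_n)$, both $\fC$ and $\fM$ are dualizable, so section \ref{sec:modules} applies. By lemma \ref{lem:sepmodule}, we have to show that $F_M$ is split in $\LMod_{\fC}(\cV_n)$. It has a right adjoint by lemma \ref{lem:modadjoints}. If $n=1$, then $\End_{\fC}(\fM)$ is semisimple by the result just recalled, and we conclude by lemmas \ref{lem:dominant} and \ref{lem:schur}. If $n\geq 2$, we apply theorem \ref{thm:criterion} with $r=n+1$ to the forgetful functor
$$U:\LMod_{\fC}(\cV_n)\to\cV_n.$$
The first hypothesis holds by lemma \ref{lem:modadjoints}, and the second by lemma \ref{lem:monadic}. The $n$-category $\End(\fM)$ is dualizable, hence finite semisimple by proposition \ref{prop:dualfs}. Finally, $U(F_M)$ is dominant by lemma \ref{lem:dominant}. So $F_M$ is split.

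We show that $(a_n)$ and $(b_n)$ imply $(a_{n+1})$. Let $\fX$ be a finite semisimple $(n+1)$-category with generator $X$. Then $\fC=\End(X)$ is a multifusion $n$-category, and $\fX\simeq\Sigma\fC$. The $\Hom$ objects of $\fX$ are dualizable by $(a_n)$. Presheaves on $\fX^{op}\boxtimes\fX$ are modules over $\fC\boxtimes\fC^{mop}$, and the diagonal bimodule is the module $\fC$. The algebra $\fC\boxtimes\fC^{mop}$ is multifusion by corollary \ref{cor:tensor}. So the diagonal bimodule is atomic by $(b_n)$, and $\fX$ is dualizable by lemma \ref{lem:dualizable}.
\end{proof}

\begin{Theorem}\label{thm:main}
Let $\fC$ be a multifusion $n$-category, and let $\fM$ be a finite semisimple left $\fC$-module $n$-category. For every $\fC$-generator $M$, the algebra $\underline{\End}(M)$ is separable, and $\fM\simeq\Mod_{\fC}(\underline{\End}(M))$ as left $\fC$-module $n$-categories.
\end{Theorem}
\begin{proof}
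By theorem \ref{thm:induction}, $\fC$ and $\fM$ are dualizable, and $\fM$ is separable. The result follows from theorem \ref{thm:anyfield}.
\end{proof}

We say that a multifusion $n$-category $\fC$ is \emph{separable} if $\Sigma\fC$ is dualizable. This condition is taken as the definition of a multifusion $n$-category in \cite{KZ}, following \cite{JF}.

\begin{Corollary}\label{cor:separable}
Let $\fC$ be a multifusion $n$-category.
\begin{enumerate}
\item It is separable, so that $\Sigma\fC$ is fully dualizable.
\item The $(n+1)$-category of finite semisimple left $\fC$-modules is $\Sigma(\fC^{mop})$, and is finite semisimple.
\item For every finite semisimple left $\fC$-module $\fM$, the monoidal $n$-category $\End_{\fC}(\fM)$ is multifusion. In particular, so is the Drinfeld center $\End_{\fC\boxtimes\fC^{mop}}(\fC)$.
\end{enumerate}
\end{Corollary}
\begin{proof}
By theorem \ref{thm:induction} and corollary \ref{cor:tensor}, $\fC$ is dualizable, and is atomic as a bimodule. The $\Hom$ objects of $\Sigma\fC$ are retracts of finite direct sums of copies of $\fC$, so they are dualizable. Hence $\Sigma\fC$ is dualizable by lemma \ref{lem:dualizable}.

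The objects of $\Sigma(\fC^{mop})$ are the separable left $\fC$-modules. These are dualizable, hence finite semisimple, and the converse is $(b_n)$. This $(n+1)$-category is finite semisimple by the first claim and proposition \ref{prop:dualfs}. The third claim follows from the second one and definition \ref{def:fs}.
\end{proof}

\subsection{Rigid Algebras}

\begin{Theorem}\label{thm:rigid}
Let $n\geq 2$, and let $A$ be an algebra in a multifusion $n$-category $\fC$. The following conditions are equivalent:
\begin{enumerate}
\item The algebra $A$ is rigid;
\item The algebra $A$ is separable;
\item The $n$-category $\Mod_{\fC}(A)$ is finite semisimple.
\end{enumerate}
\end{Theorem}
\begin{proof}
Condition 2 implies condition 1 by definition. It implies condition 3 by propositions \ref{prop:proj} and \ref{prop:dualfs}.

Let $C$ be a generator of $\fC$, so that $C\Box A$ generates $\Proj_{\fC}(A)$. If $\Proj_{\fC}(A)$ is finite semisimple, then $A$ is separable by $(b_n)$ and proposition \ref{prop:proj}. This is the case under condition 3, since $\Proj_{\fC}(A)$ is a Cauchy complete full subcategory of $\Mod_{\fC}(A)$ with a generator.

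It remains to show that a rigid algebra $A$ is separable. Let $n\geq 3$. We apply theorem \ref{thm:criterion} with $r=n$ to the 1-morphism $\mu$ and the forgetful functor $U:\Bimod_{\fC}(A)\to\fC$. The first two hypotheses follow from rigidity and lemma \ref{lem:monadic}, as the $\Hom$ objects of $\fC$ have adjoints. The unit of $A$ provides a section of $U(\mu)$. Whiskering with this section is left inverse to whiskering with $U(\mu)$, so $U(\mu)$ is dominant. Hence $\mu$ is split.

For $n=2$, this implication is due to \cite{D9,D10}, and we can recover it as follows. We have $\Proj_{\fC}(A)\simeq\Sigma\mathcal{A}$, where $\mathcal{A}$ is the monoidal category of module endomorphisms of $C\Box A$. Its underlying category $\Hom_{\fC}(C,C\Box A)$ is finite semisimple. Its objects have the form $(C\Box\mu)\circ(\phi\Box A)$ for a 1-morphism $\phi$ of $\fC$, so they have right adjoints. Taking right adjoints is a fully faithful contravariant endofunctor of $\mathcal{A}$. It permutes the finitely many simple objects, so it is an equivalence. Thus, $\mathcal{A}$ is multifusion. Then $\Sigma\mathcal{A}$ is finite semisimple by corollary \ref{cor:separable} and proposition \ref{prop:dualfs}, so $A$ is separable.
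\end{proof}

\subsection{Arbitrary Fields}

We return to the setting of section \ref{sec:modules}, with $\kk$ arbitrary. Let $n\geq 2$, and let $\fM$ be a dualizable left $\fC$-module with $\fC$-generator $M$. By lemma \ref{lem:modadjoints}, the 1-morphism $F_M$ of $\LMod_{\fC}(\cV_n)$ has a dimension, which we denote by $\Dim(\fM,M)$. We have $\Fun_{\fC}(\fC,\fM)\simeq\fM$, so lemma \ref{lem:dominant} allows us to view it as an element of $\Omega^n(\fM,M)$.

\begin{Theorem}\label{thm:dimension}
Assume that $\Omega^n(\fM,M)=\kk$. Then $\underline{\End}(M)$ is separable if and only if $\Dim(\fM,M)\neq 0$. In characteristic zero, $\Dim(\fM,M)$ is a totally positive algebraic integer.
\end{Theorem}
\begin{proof}
By theorem \ref{thm:anyfield}, the algebra is separable if and only if $\fM$ is. If the dimension is non-zero, then $F_M$ is split by lemma \ref{lem:cotrace}, so $\fM$ is separable. If $\fM$ is separable, then $\End_{\fC}(\fM)$ is finite semisimple by lemma \ref{lem:sepmodule} and proposition \ref{prop:dualfs}. So the second part of proposition \ref{prop:positive} applies to $F_M$, and the dimension is non-zero. In characteristic zero, $\fM$ is always separable by theorem \ref{thm:induction}, and the same proposition gives positivity.
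\end{proof}

\begin{Example}
Assume that $\Omega^n\fC=\kk$. Regard $\fC$ as a module over $\fC\boxtimes\fC^{mop}$, with generator $I$. The scalar $\Dim(\fC,I)$ is then a global dimension for $\fC$. By lemma \ref{lem:dualizable} and theorem \ref{thm:dimension}, it is non-zero if and only if $\fC$ is separable.
\end{Example}

\begin{Example}\label{ex:charp}
Let $\kk$ have characteristic $p>0$, and let $n\geq 1$. Let $\fC=\bigoplus_{g\in\mathbb{Z}/p}n\Vect$ be the group algebra of $\mathbb{Z}/p$ in $\cV_n$, and let $\fM=n\Vect$ with the trivial action. Both are dualizable, and $\fC$ is multifusion. We have $\End_{\fC}(\fM)\simeq\Fun(\mathrm{B}\mathbb{Z}/p,n\Vect)$. Thus, $\Omega^{n-1}\End_{\fC}(\fM)$ is the category of finite dimensional representations of $\mathbb{Z}/p$, which is not semisimple. By lemma \ref{lem:sepmodule}, $\fM$ is not separable. By proposition \ref{prop:proj}, it is not the $n$-category of modules over any separable algebra. For $n\geq 2$, theorem \ref{thm:anyfield} then gives a rigid algebra in $\fC$ that is not separable. So theorems \ref{thm:main} and \ref{thm:rigid} both require characteristic zero.
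\end{Example}

\begin{Remark}
In positive characteristic, we make no claim about finite semisimple $n$-categories that are not dualizable. The reconstruction of a module from the algebra $\underline{\End}(M)$ already fails there for $n=2$, as shown by the last remark in section 5 of \cite{D4}.
\end{Remark}

\end{document}
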